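# Time-consistent risk measures are backward SDEs: representation without domination or convexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Coquet, Hu, Mémin and Peng asked whether every sufficiently regular time-consistent nonlinear expectation comes from a backward stochastic differential equation (BSDE). We answer this for cash-additive expectations of bounded random variables, in any separable filtration, without domination or convexity. If the expectation is strictly monotone and satisfies dominated convergence, it solves a BSDE whose generator is automatically continuous and locally of quadratic growth. If it is only relevant and has the Fatou property, its risk processes are still càdlàg semimartingales, and they are the minimal supersolutions of a BSDE with a lower semicontinuous generator. In the Brownian filtration we determine exactly which generators occur.

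## 1. Introduction

### 1.1 The problem

Fix a filtered probability space $(\Omega,(\mathcal F_t)_{t\le T},P)$ satisfying the usual conditions, with $\mathcal F_0$ trivial. Put $L^\infty=L^\infty(\mathcal F_T)$. A **dynamic expectation** is a family of increasing maps $\mathcal E_t:L^\infty\to L^\infty(\mathcal F_t)$ such that

$$\mathcal E_t[0]=0,\qquad \mathcal E_t[\xi+\eta]=\mathcal E_t[\xi]+\eta\quad(\eta\in L^\infty(\mathcal F_t)),\qquad \mathcal E_s\circ\mathcal E_t=\mathcal E_s\quad(s\le t).$$

Equivalently, $\rho_t(X)=\mathcal E_t[-X]$ is a normalized time-consistent monetary risk measure. We use two standard conditions.

- **(F)** *Fatou property.* If $\xi_n\uparrow\xi$ with $\xi_n,\xi\in L^\infty$, then $\mathcal E_t[\xi_n]\uparrow\mathcal E_t[\xi]$ for all $t$. This is continuity from above of $\rho$.
- **(R)** *Relevance.* $\mathcal E_0[\varepsilon 1_B]>0$ whenever $\varepsilon>0$ and $P(B)>0$.

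We call $\mathcal E$ **regular** if $\mathcal E_0$ has the following two properties.

- *Strict monotonicity.* If $\xi\ge\xi'$ and $\mathcal E_0[\xi]=\mathcal E_0[\xi']$, then $\xi=\xi'$.
- *Dominated convergence.* $\mathcal E_0[\xi_n]\to\mathcal E_0[\xi]$ for uniformly bounded $\xi_n\to\xi$ a.s. It suffices to check this for monotone sequences.

Regularity implies (R). It also implies (F): the variable $\lim_n\mathcal E_t[\xi_n]$ is at most $\mathcal E_t[\xi]$, and both have the same value under $\mathcal E_0$.

The basic examples are Peng's $g$-expectations, defined by BSDEs. Coquet, Hu, Mémin and Peng [6] asked whether all sufficiently regular examples are of this kind. Peng emphasized the question in his ICM lecture [22].

### 1.2 Previous results

**Under domination.** In the Brownian filtration, [6] gives a positive answer for strictly monotone, cash-additive $\mathcal E$ satisfying $\mathcal E[\xi+\eta]-\mathcal E[\xi]\le\mathcal E^{\lambda}[\eta]$. Here $\mathcal E^\lambda$ is the $g$-expectation with generator $\lambda|z|$. Royer [24] and Cohen [5] extended this to Brownian–Poisson and to general separable filtrations. Peng [21] treated generators depending on $y$, and Zheng and Li [28] treated uniformly continuous domination.

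Hu, Ma, Peng and Yao [17] and Zheng [26] obtained quadratic generators. They assume independent increments, together with domination or absolute continuity and convergence hypotheses.

**Under convexity.** Bion-Nadal [2], extending Delbaen [8], proved that risk processes have càdlàg versions if some equivalent measure has zero penalty. Under that hypothesis, Delbaen, Peng and Rosazza Gianin [10] represented the penalty as an integral in the Brownian filtration; see [25] for Poisson jumps. The recent quadratic representations of Zheng [27] and of Ferrari, Laeven, Rosazza Gianin and Zullino [14] assume convexity, a Brownian filtration and an a priori bound by a quadratic $g$-expectation.

Our hypotheses involve no comparison with a given BSDE, no independence of increments and no convexity.

### 1.3 Results

A bounded adapted process $Y$ is an *$\mathcal E$-supermartingale* if $\mathcal E_s[Y_t]\le Y_s$ for $s\le t$. We define $\mathcal E$-submartingales and $\mathcal E$-martingales in the same way.

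**Theorem 1.** *Assume (F) and (R). For every $\xi\in L^\infty$, the process $\mathcal E_\cdot[\xi]$ has a càdlàg modification. Every bounded càdlàg $\mathcal E$-supermartingale is a semimartingale.*

The non-degeneracy condition of [2] says that if $P(B)>0$, then $\mathcal E_0[-\lambda1_B]<0$ for some $\lambda>0$. For convex $\mathcal E$ it implies (R). So the zero-penalty hypothesis in [2] is not needed for a càdlàg modification.

For the remaining results, assume that $L^2(\mathcal F_T)$ is separable. We write $H\cdot X$ for stochastic and Stieltjes integrals. By [7], countably many strongly orthogonal martingales generate all square-integrable martingales. After normalization, this gives martingales $M=(M^i)$, predictable sets $S_i$ and a predictable integrable increasing process $C$ with

$$\langle M^i,M^j\rangle=\delta_{ij}\,1_{S_i}\cdot C.$$

Let $\mu=P\otimes dC$ on the predictable $\sigma$-field $\mathcal P$. The abbreviation "a.e." refers to $\mu$. An *integrand* is a predictable $\ell^2$-valued process $Z$ with $Z^i=0$ off $S_i$ and $\int_0^T|Z|^2dC<\infty$ a.s. Every locally square-integrable martingale null at $0$ equals $Z\cdot M$ for an a.e. unique integrand, and $\langle Z\cdot M\rangle=|Z|^2\cdot C$.

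There are closed convex symmetric sets $D_c=D_c(\omega,t)\subset\ell^2$, increasing in $c\in\mathbb N$, such that

$$|\Delta(Z\cdot M)|\le c\iff Z\in D_c\ \text{ a.e.}$$

They are constructed in Section 3.2 and do not depend on $\mathcal E$. Put $D=\bigcup_cD_c$. In the filtration of a $d$-dimensional Brownian motion $W$, we have $M=W$, $C_t=t$ and $D_c=\mathbb R^d$.

**Definition.** A **generator** is a $\mathcal P\otimes\mathcal B(\ell^2)$-measurable function $g(t,z)=g(\omega,t,z)\in(-\infty,\infty]$, defined for $z\in D$, with the following properties a.e.

1. $g(t,0)=0$, and $g(t,\cdot)$ is lower semicontinuous on each $D_c$.
2. For each $c$ there are predictable processes $a^\gamma$ with values in $[0,\infty]$, $\gamma\in\mathbb N$, such that
$$g(t,z)\ge-a_t^\gamma-\gamma|z|^2\ \text{ on }D_c,\qquad \lim_{\gamma\to\infty}\int_0^Ta^\gamma\,dC=0\ \text{ a.s.}\tag{Q}$$

We call $g$ **continuous quadratic** if $-g(t,-z)$ is also a generator. This means that $g$ is finite and continuous on each $D_c$, and that $|g|\le a^\gamma+\gamma|z|^2$ there, with $a^\gamma$ as in (Q). We identify generators that agree for a.e. $(\omega,t)$.

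Every bounded semimartingale has a unique decomposition

$$Y=Y_0+Z\cdot M-k\cdot C-K,\tag{1}$$

where $k$ is predictable and $K$ is a predictable finite variation process carried by a $\mu$-null predictable set. Here $Z\in D_c$ for $c\ge4\|Y\|_\infty$. We call $Y$ a **$g$-supersolution** if $k\ge g(Z)$ a.e. and $K$ is increasing. Supersolutions are bounded by definition.

**Theorem 2.** *Assume (F) and (R). There is a unique generator $g$ whose supersolutions are exactly the bounded càdlàg $\mathcal E$-supermartingales. Consequently, $\mathcal E_\cdot[\xi]$ is the smallest $g$-supersolution with $Y_T\ge\xi$. Moreover, $\mathcal E$ is convex if and only if $g$ is convex in $z$.*

The next theorem is our answer to the question of [6].

**Theorem 3.** *If $\mathcal E$ is regular, its generator is continuous quadratic. For every $\xi\in L^\infty$, the process $\mathcal E_\cdot[\xi]$ is the unique bounded solution of*

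$$Y_t=\xi+\int_{(t,T]}g(s,Z_s)\,dC_s-\int_{(t,T]}Z_s\,dM_s.\tag{2}$$

*For every bounded càdlàg $\mathcal E$-supermartingale $Y$ there is a unique predictable increasing $V$, with $V_0=0$, such that $Y+V$ is locally an $\mathcal E$-martingale.*

**Theorem 4.** *Let the filtration be Brownian.*

*(a) The map $\mathcal E\mapsto g$ is a bijection from the dynamic expectations satisfying (F) and (R) onto the generators satisfying*

> **(NA)** *every $g$-supersolution with $Y_0=0$ and $Y_T\ge0$ has $Y_T=0$.*

*Conditions (Q) and (NA) are automatic if $g\ge-\lambda(|z|+|z|^2)$ for a constant $\lambda>0$.*

*(b) A strictly monotone dynamic expectation is given by the unique bounded solutions of (2), for some continuous quadratic $g$, if and only if it is regular.*

For $Q\sim P$, the linear expectation $E_Q[\,\cdot\mid\mathcal F_t]$ is regular. Let $g^Q$ be its generator. In the Brownian case, $g^Q(t,z)=q_t^{\top}z$, where $q$ is the Girsanov kernel of $Q$.

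**Corollary 5.** *Assume (F) and (R). For $Q\sim P$ and $s\le t$, the minimal penalty*
$$\alpha_{s,t}(Q)=\operatorname*{ess\,sup}_{\xi\in L^\infty(\mathcal F_t)}\big(E_Q[\xi\mid\mathcal F_s]-\mathcal E_s[\xi]\big)$$
*satisfies*
$$\alpha_{s,t}(Q)=E_Q\Big[\int_{(s,t]}\sup_{z\in D}\big(g^Q(u,z)-g(u,z)\big)\,dC_u\ \Big|\ \mathcal F_s\Big].$$

This identifies the penalty cocycle of [2] on equivalent measures. It extends [10] to all separable filtrations and removes the zero-penalty hypothesis.

**Scope.** We treat bounded terminal values. Some of the earlier results allow unbounded terminal values, or dispense with cash additivity or strict monotonicity, and those aspects are not subsumed here. Section 7 shows that cash additivity, continuity and relevance cannot simply be dropped.

**Method.** Domination and convexity usually supply the a priori estimates. We use a different fact: $\mathcal E$-supermartingales can be pasted along predictable sets. If an estimate fails, pasting produces an approximate free lunch on one *fixed* event, which (F) and (R) exclude.

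Standard facts from stochastic calculus are in [12, 18, 23]. "Locally" means along stopping times $\tau_m\le T$ with $P(\tau_m=T)\to1$. Predictable càdlàg processes are locally bounded. We write $\mathbb T_n=\{t_j=jT2^{-n}:0\le j\le2^n\}$ and $\mathbb T=\bigcup_n\mathbb T_n$.

## 2. Proof of Theorem 1

Assume (F) and (R) throughout Sections 2 and 3.

### 2.1 Elementary facts

If $\xi=\xi'$ on $F\in\mathcal F_t$, then $|\xi-\xi'|\le b1_{F^c}$ for some constant $b$. Monotonicity and cash additivity give *locality*: $\mathcal E_t[\xi]=\mathcal E_t[\xi']$ on $F$.

By (F), $\mathcal E_t[\xi]\le\liminf_n\mathcal E_t[\xi_n]$ for uniformly bounded $\xi_n\to\xi$ a.s. Hence:

**(L)** If uniformly bounded $\mathcal E$-supermartingales converge in probability at each time, the limit is an $\mathcal E$-supermartingale.

An *elementary set* is a finite union of sets $F\times(s,t]$ with $F\in\mathcal F_s$.

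**(P)** If $Y,Y'$ are $\mathcal E$-supermartingales and $A$ is elementary, then $1_A\cdot Y+1_{A^c}\cdot Y'$ is an $\mathcal E$-supermartingale.

Indeed, within one interval of a partition defining $A$, the inequality follows from locality and cash additivity. Time consistency joins the intervals. Taking $Y'=0$ gives $\mathcal E_0[(1_A\cdot Y)_T]\le0$.

**Lemma 6.** *Let $\xi_n\in L^\infty$ be uniformly bounded below, with $\mathcal E_0[\xi_n]\le0$. If $\varepsilon>0$ and $(\varepsilon1_B-\xi_n)^+\to0$ in probability, then $P(B)=0$.*

*Proof.* Along a subsequence, $\xi_n\wedge\varepsilon1_B\to\varepsilon1_B$ boundedly and a.s. So $\mathcal E_0[\varepsilon1_B]\le0$, and (R) applies. ∎

### 2.2 Càdlàg modification

Let $Y_t=\mathcal E_t[\xi]$ and fix $u<v$. Let $U_n$ be the number of upcrossings of $[u,v]$ along $\mathbb T_n$. Put $U=\sup_nU_n$ and $B=\{U=\infty\}$.

On $\mathbb T_n$, hold one unit of $Y$ from each visit below $u$ until the next visit above $v$, but start only after $m$ upcrossings are complete. The gain $G$ vanishes on $\{U<m\}$ and satisfies

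$$\mathcal E_0[G]\le0,\qquad G\ge(v-u)(U_n-m)^+-2\|\xi\|_\infty.$$

Choose $n=n(m)$ with $P(B\cap\{U_n<2m\})\le1/m$. Lemma 6 gives $P(B)=0$.

Thus the right limits $Y_{t+}$ along $\mathbb T$ exist. With $Y_{T+}=\xi$, they form an adapted càdlàg process. For $t<T$, take $s_n\in\mathbb T$ decreasing strictly to $t$. Then

$$Y_{t+}=\mathcal E_t[Y_{t+}]\le\liminf_n\mathcal E_t[Y_{s_n}]=Y_t,$$
$$Y_t-Y_{t+}=\mathcal E_t[\xi-Y_{t+}]\le\liminf_n\mathcal E_t[\xi-Y_{s_n}]=0.$$

The last equality holds because $\mathcal E_{s_n}[\xi-Y_{s_n}]=0$. So $Y_{t+}$ is a modification of $Y$. We always use this version.

### 2.3 The semimartingale property

We use discrete Doob decompositions, as in the no-arbitrage proofs of the semimartingale property [1, 11]; see also [19]. Those proofs rescale positions, whereas (P) allows only the positions $0$ and $1$. We replace rescaling by random thinning.

Let $Y$ be a bounded càdlàg $\mathcal E$-supermartingale. After replacing $\mathcal E$ by $b^{-1}\mathcal E[b\,\cdot]$ and $Y$ by $Y/b$, we may assume $|Y|\le1$. On $\mathbb T_n$, for $L\ge1$, put

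$$\Delta_j=Y_{t_j}-Y_{t_{j-1}},\quad m_j=E[\Delta_j\mid\mathcal F_{t_{j-1}}],\quad V_n=\sum_j|m_j|,\quad I_j=1_{\{\sum_{i<j}|m_i|<L\}}.$$

Then $V_n\wedge L\le\sum_jI_j|m_j|\le L+2$, and $|\sum_jI_j\Delta_j|\le2$. The identity $\Delta_j^2=Y_{t_j}^2-Y_{t_{j-1}}^2-2Y_{t_{j-1}}\Delta_j$ gives $E\sum_jI_j\Delta_j^2\le1+2(L+2)\le7L$. By Doob's inequality, for predictable $|h_j|\le1$,

$$E\max_l\Big|\sum_{j\le l}I_jh_j(\Delta_j-m_j)\Big|^2\le28L.\tag{3}$$

**Step 1: $L^{-1}\sum_jI_j\Delta_j^2\to0$ in probability as $L\to\infty$, uniformly in $n$.**

Fix $\delta\in(0,1)$. Put $h_1=0$. Put $h_{j+1}=h_j+\Delta_j$ if this has modulus at most $\delta$, and otherwise reset $h_{j+1}=0$. Each reset ends a separate time interval over which $Y$ moves by more than $\delta$. Since $Y$ is càdlàg, the number of resets is bounded by a finite random variable $\nu_\delta$ that does not depend on $n$.

Summing $\Delta_j^2=(h_j+\Delta_j)^2-h_j^2-2h_j\Delta_j$ gives

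$$\sum_jI_j\Delta_j^2\le\delta^2+4\nu_\delta+2\delta(L+2)+2\Big|\sum_jI_jh_j(\Delta_j-m_j)\Big|.$$

Divide by $L$ and use (3). Let $L\to\infty$ and then $\delta\to0$.

**Step 2: if $Y$ is not a semimartingale, then $V_n\to\infty$ in probability on a fixed event $B$ with $P(B)>0$.**

The Bichteler–Dellacherie theorem [12, Ch. VIII] says that a càdlàg adapted process is a semimartingale if its integrals of dyadic simple predictable integrands bounded by $1$ are bounded in probability. So there are $\eta>0$ and such integrands $H^i$ for which the events

$$B_i=\{|(H^i\cdot Y)_T|>2^{i+1}\}$$

have probability at least $\eta$. Let $B=\limsup_iB_i$, so that $P(B)\ge\eta$.

Once $\mathbb T_n$ contains the grid of $H^i$, inequality (3) with $L=2^i$ gives $P(B_i\cap\{V_n<2^i\})\le28\cdot2^{-i}$. Approximating $\bigcup_{i\ge m}B_i$ by finite unions, we obtain

$$\limsup_nP(B\cap\{V_n<2^m\})\le28\sum_{i\ge m}2^{-i}.$$

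The left side is nondecreasing in $m$, so it is zero for every $m$.

**Step 3: thinning.**

Suppose such a $B$ exists. Choose $L=L(n)\to\infty$ with $P(B\cap\{V_n<L\})\to0$. On an auxiliary space take independent Bernoulli variables $\beta_j$ with mean $1/L$. Put $h_j=1_{\{m_j>0\}}$ and $G_l=\sum_{j\le l}\beta_jI_jh_j\Delta_j$. Then

$$G_l-\frac1L\sum_{j\le l}I_jm_j^+=\sum_{j\le l}\Big(\beta_j-\frac1L\Big)I_jh_j\Delta_j+\frac1L\sum_{j\le l}I_jh_j(\Delta_j-m_j).$$

Given $\omega$, the first sum on the right has independent centred terms with total variance at most $L^{-1}\sum_jI_j\Delta_j^2$. By Kolmogorov's inequality, Step 1 and (3), the right side tends to $0$ uniformly in $l$, in probability on the product space. By Fubini's theorem, we can fix deterministic values $\beta_j\in\{0,1\}$ for each $n$ so that this convergence holds under $P$.

Moreover,
$$2\sum_jI_jm_j^+=\sum_jI_j|m_j|+\sum_jI_j\Delta_j-\sum_jI_j(\Delta_j-m_j).$$
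It follows that $\min_lG_l\to0$ and $(\tfrac121_B-G_{2^n})^+\to0$ in probability.

Stop $G$ when it first falls below $-1$. This changes it with vanishing probability. The resulting terminal gain is at least $-3$ and equals $(1_A\cdot Y)_T$ for an elementary set $A$. Lemma 6 gives $P(B)=0$, a contradiction. ∎

## 3. Proof of Theorem 2

### 3.1 Pasting along predictable sets

Let $\mathcal S$ be the set of càdlàg processes, null at $0$, that are locally bounded $\mathcal E$-supermartingales. That is, each $Y^{\tau_m}$ is a bounded $\mathcal E$-supermartingale for some localizing sequence $\tau_m$. By Theorem 1, the elements of $\mathcal S$ are semimartingales.

**Lemma 7.**

1. *If $Y\in\mathcal S$ and $Y^\tau$ is bounded, then $Y^\tau$ is an $\mathcal E$-supermartingale.*
2. *The only increasing process in $\mathcal S$ is $0$.*
3. *If $Y\in\mathcal S$ and $V$ is predictable, increasing and null at $0$, then $Y-V\in\mathcal S$.*
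4. *If $Y^n\in\mathcal S$ converge to $Y$ uniformly in probability and $\sup_n|\Delta Y^n|$ is locally bounded, then $Y\in\mathcal S$.*
5. *If $Y,Y'\in\mathcal S$ and $A\in\mathcal P$, then $1_A\cdot Y+1_{A^c}\cdot Y'\in\mathcal S$.*

*Proof.* By (P), a bounded càdlàg $\mathcal E$-supermartingale remains one when stopped at a $\mathbb T_n$-valued time. By (L), the same holds for any stopping time. Applying (L) to $Y^{\tau\wedge\tau_m}$ proves 1. Part 2 follows from (R), and part 3 from monotonicity.

For 4, localize so that $|Y|\le b$ and $|\Delta Y^n|\le c$. Stop $Y^n$ when $|Y^n|$ first exceeds $b+1$, and apply 1 and (L).

For 5, the sets $A$ with the stated property include the elementary sets. They form a monotone class, by 4 and dominated convergence for stochastic integrals. ∎

### 3.2 Decomposable sets

Let $\mathbb X=L^2(\mu;\ell^2)\times L^1(\mu)$. This space is separable, because $\mathcal P$ is countably generated up to $\mu$-null sets. A set $\mathcal K\subset\mathbb X$ is *decomposable* if $1_Ax+1_{A^c}x'\in\mathcal K$ for all $x,x'\in\mathcal K$ and $A\in\mathcal P$.

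The next lemma is due to Hiai and Umegaki [16]. Delbaen [8] used a similar pointwise description for stable sets of measures.

**Lemma 8.** *Let $\mathcal K\ni0$ be closed and decomposable, with a dense sequence $(x^j)$. Let $\Gamma(\omega,t)$ be the closure of $\{x^j(\omega,t):j\ge1\}$. Then $\mathcal K=\{x\in\mathbb X:x\in\Gamma\text{ a.e.}\}$. If $\mathcal K$ is convex, so is $\Gamma$ a.e.*

*Proof.* The inclusion "$\subset$" follows by taking a.e. convergent subsequences. Conversely, let $x\in\Gamma$ a.e. Let $A_j$ be the set where $j$ is the first index with $|x^j-x|<\varepsilon$. The finite sums $\sum_{j\le J}1_{A_j}x^j$ lie in $\mathcal K$. They converge in $\mathbb X$ to an element that is pointwise within $\varepsilon$ of $x$. Since $\mu$ is finite and $\varepsilon$ is arbitrary, $x\in\mathcal K$. For the last claim, consider rational convex combinations of the $x^j$. ∎

The graph of $\Gamma$ is measurable, since $\operatorname{dist}(y,\Gamma)=\inf_j|y-x^j|$.

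Apply the lemma to the square-integrable integrands with $|\Delta(Z\cdot M)|\le c$, taking the second coordinate to be zero. This produces the sets $D_c$. Their defining property extends to all integrands by localization.

We also use the measurable selection theorem [4, Ch. III] in the following form. Suppose a product-measurable set has nonempty sections in a separable Banach space, over a set of $(\omega,t)$ that is not $\mu$-null. Then it has a bounded predictable selection on some $A\in\mathcal P$ with $\mu(A)>0$. We extend such selections by $0$ outside $A$.

### 3.3 Construction of the generator

Define
$$\mathcal K_c=\{(Z,k)\in\mathbb X:\ Z\in D_c\text{ a.e.},\ Z\cdot M-k\cdot C\in\mathcal S\}.$$

This set contains $0$ and is decomposable by Lemma 7(5). It is also closed. Indeed, a convergent sequence has a subsequence with $k^*=\sup_n|k^n|\in L^1(\mu)$. The corresponding processes converge uniformly in probability, and their jumps are at most $c+k^*\Delta C$. So Lemma 7(4) applies.

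Let $(Z^{c,j},k^{c,j})_j$ be dense in $\mathcal K_c$, and let $\Gamma_c$ be given by Lemma 8. By Lemma 7(3), $(Z^{c,j},k^{c,j}+q)\in\mathcal K_c$ for rational $q\ge0$. Hence $\Gamma_c$ is a.e. stable under increasing the last coordinate.

For $c\le c'$, the sets $\Gamma_c$ and $\Gamma_{c'}\cap(D_c\times\mathbb R)$ contain $0$ and have the same bounded selections. So they agree a.e. We may therefore define

$$g(t,z)=\inf\{k:(z,k)\in\Gamma_c\},\qquad z\in D_c.$$

The epigraph of $g$ over $D_c$ is $\Gamma_c$. Thus $g$ is measurable, and lower semicontinuous on $D_c$.

Let $Z\in D_c$ be an integrand, and let $k$ be predictable with $\int_0^T|k|\,dC<\infty$. Restricting to $\{|Z|+|k|\le n\}$ and using Lemma 7(4) and (5), we obtain

$$Z\cdot M-k\cdot C\in\mathcal S\iff k\ge g(Z)\ \text{ a.e.}\tag{4}$$

Since $0\in\mathcal S$, we have $g(t,0)\le0$. By (4) and Lemma 7(2), each set $\{g(t,0)\le-\varepsilon\}$ is null. So $g(t,0)=0$.

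### 3.4 The quadratic bound

Fix $c$ and put
$$a^\gamma=\sup_j\big(-k^{c,j}-\gamma|Z^{c,j}|^2\big)^+.$$
Then $g\ge-a^\gamma-\gamma|z|^2$ on $D_c$, and $a^\gamma$ decreases in $\gamma$.

**Lemma 9.** *We have $a^\gamma\Delta C\le c$, and $\int_0^Ta^\gamma dC\to0$ a.s.*

*Proof.* Let $(Z,k)\in\mathcal K_c$ and $Y=Z\cdot M-k\cdot C$. The predictable set $A=\{-k\Delta C>c\}$ contains finitely many points of each path, and $\Delta Y>0$ on $A$. So $1_A\cdot Y\in\mathcal S$ is increasing. By Lemma 7(2), $A$ is evanescent. This proves the first claim.

Fix $\varepsilon>0$ and let $B=\{\int_0^Ta^\gamma dC>\varepsilon\text{ for all }\gamma\}$. For each $\gamma$, let $\tilde a$ be the maximum of finitely many of the terms defining $a^\gamma$, chosen so that
$$P\Big(B\cap\Big\{\int_0^T\tilde a\,dC\le\varepsilon\Big\}\Big)\le1/\gamma.$$
Pasting the corresponding pairs and the zero pair gives $(Z,k)\in\mathcal K_c$ with $-k=\tilde a+\gamma|Z|^2$.

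The process $V=-k\cdot C$ is increasing, with jumps at most $c$. Let $\tau=\inf\{t:V_t\ge\varepsilon\}\wedge T$ and $N=(Z\cdot M)^\tau$. Then $\gamma\langle N\rangle_T\le V_\tau\le\varepsilon+c$, so
$$E\sup_tN_t^2\le4(\varepsilon+c)/\gamma.$$

Stop $N+V^\tau$ when $|N|$ first exceeds $1$. This gives $\mathcal E$-supermartingales that are null at $0$ and bounded by $1+\varepsilon+2c$. Their terminal values $\xi_\gamma$ satisfy $(\varepsilon1_B-\xi_\gamma)^+\to0$ in probability. Lemma 6 gives $P(B)=0$. ∎

In particular, $\inf_\gamma a^\gamma<\infty$ a.e. So $g>-\infty$, and $g$ is a generator. The times $\tau_\gamma=\inf\{t:\int_0^ta^\gamma dC>1\}\wedge T$ satisfy

$$\int_{(0,\tau_\gamma]}a^\gamma dC\le1+c,\qquad P(\tau_\gamma=T)\to1.\tag{5}$$

### 3.5 End of the proof

Let $Y$ be a bounded càdlàg $\mathcal E$-supermartingale, decomposed as in (1). The negative variation of $K$ equals $1_A\cdot Y$ for a $\mu$-null predictable set $A$. It vanishes by Lemma 7(5) and (2), so $K$ is increasing. Pasting with $0$ on a null set carrying $K$ gives $Z\cdot M-k\cdot C\in\mathcal S$. By (4), $Y$ is a supersolution. The converse follows from (4) and Lemma 7(3) and (1).

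In particular, $\mathcal E_\cdot[\xi]$ is a supersolution. Every supersolution with $Y_T\ge\xi$ satisfies $Y_t\ge\mathcal E_t[Y_T]\ge\mathcal E_t[\xi]$.

For uniqueness, let $g$ and $\tilde g$ be different generators. After exchanging them if necessary, selection gives a bounded $Z\in D_c$ and a rational $q$ with $g(Z)\le q<\tilde g(Z)$ on a non-null set $A$. Suitably stopped, $Z\cdot M-q1_A\cdot C$ is a supersolution for $g$ but not for $\tilde g$.

If $\mathcal E$ is convex, then so are $\mathcal K_c$, $\Gamma_c$ and $g$. If $g$ is convex, then convex combinations of supersolutions are supersolutions, so $\mathcal E$ is convex. ∎

## 4. Proof of Theorem 3

The conjugate $\mathcal E^*_t[\xi]=-\mathcal E_t[-\xi]$ is also regular. Let $g^*$ be its generator, and put $h(t,z)=-g^*(t,-z)$. By Theorem 2, the bounded càdlàg $\mathcal E$-submartingales are the processes (1) with $k\le h(Z)$ and $K$ decreasing. We show that $g=h$.

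### 4.1 The inequality $h\le g$

Suppose it fails. Selection gives a bounded $Z\in D_c$ and rationals $q<q'$ with $g(Z)\le q<q'\le h(Z)$ on a non-null set $A$. Put
$$Y=Z\cdot M-q1_A\cdot C,\qquad Y'=Z\cdot M-q'1_A\cdot C.$$
Whenever $Y^\tau$ and $Y'^\tau$ are bounded, we have $Y_\tau\ge Y'_\tau$ and $\mathcal E_0[Y_\tau]\le0\le\mathcal E_0[Y'_\tau]$. Strict monotonicity gives $Y_\tau=Y'_\tau$. Hence $\mu(A)=0$, a contradiction.

It follows that every bounded càdlàg $\mathcal E$-martingale satisfies

$$K=0,\qquad k=g(Z)=h(Z).\tag{6}$$

The sets $\Lambda_c=\{z\in D_c:g(t,z)\le h(t,z)\}$ are closed, since $g-h$ is lower semicontinuous on $D_c$. On $\Lambda_c$ we have $g=h$ and

$$|g(t,z)|\le a_t^\gamma+\gamma|z|^2.\tag{7}$$

Here $a^\gamma$ now denotes the larger of the two processes that Lemma 9 gives for $\mathcal E$ and $\mathcal E^*$. It still satisfies (5).

It remains to show that $\Lambda_c=D_c$. For this we need a bound on short time intervals.

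### 4.2 Short intervals

The proof of the next lemma is modelled on the classical argument for regular potentials.

**Lemma 10.** *Let $N$ be a bounded quasi-left-continuous martingale. For consecutive points $t_{j-1},t_j$ of $\mathbb T_n$, put*
$$R^n_t=\mathcal E_t[N_{t_j}]-N_t,\qquad t_{j-1}\le t<t_j.$$
*Then $r_n=\sup_{t<T}|R^n_t|\to0$ a.s.*

*Proof.* Let $O^n_t$ be the oscillation of $N$ on $[t,(t+T2^{-n})\wedge T]$. For $t\in\mathbb T$ put $U^n_t=\mathcal E_t[O^n_t]$. Then $R^n_t\le U^n_t$, and $U^n_t$ decreases in $n$. By right continuity, and by symmetry between $\mathcal E$ and $\mathcal E^*$, it suffices to show that $\sup_{t\in\mathbb T}U^n_t\to0$.

Fix $\varepsilon>0$. The stopping times $\sigma_n=\inf\{t\in\mathbb T:U^n_t>\varepsilon\}$, with $\inf\emptyset=\infty$, increase to a limit $\sigma$. Put $B=\{\sigma\le T\}$. Let $\theta_n=\inf\{t\in\mathbb T_m:U^n_t>\varepsilon\}$, with $m=m(n)$ so large that
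$$P(\sigma_n<\infty,\ \theta_n>\sigma_n+1/n)\le2^{-n}.$$
Almost surely, $\sigma_n\le\theta_n\to\sigma$ on $B$, and $\theta_n=\infty$ eventually off $B$.

Set $O^n_\infty=U^n_\infty=0$. We claim that $O^n_{\theta_n}\to0$ a.s. On the part of $B$ where $\sigma_n=\sigma$ eventually, this follows from right continuity of $N$. On the rest of $B$, quasi-left-continuity shows that $N$ is continuous at $\sigma$, which again gives the claim.

By locality and time consistency, replacing $O^n_t$ by $U^n_t$ on $\{\theta_n=t\}$ does not change the value of $\mathcal E_0$. Doing this for each of the finitely many values $t$ gives
$$\mathcal E_0[\varepsilon1_{\{\theta_n<\infty\}}]\le\mathcal E_0[U^n_{\theta_n}]=\mathcal E_0[O^n_{\theta_n}]\to0.$$
Thus $\mathcal E_0[\varepsilon1_B]=0$, and $P(B)=0$. ∎

### 4.3 The equality $g=h$

Suppose it fails. By selection and stopping, there is a bounded martingale $N=Z\cdot M$ such that $h(Z)<g(Z)$ on a non-null set $A$ and $Z=0$ off $A$. The set $\{\Delta C>0\}$ is a countable union of graphs of predictable times. After shrinking $A$ and stopping again, we are in one of two cases.

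**Case 1: $A$ is contained in the graph $[\![\sigma]\!]$ of a predictable time.**

Let $Y=\mathcal E_\cdot[N_T]$. By locality and right continuity, $Y_\sigma=N_T$ on $\{\sigma\le T\}$. Therefore
$$1_{[\![\sigma]\!]}\cdot Y=N-Y_{\sigma-}1_{[\![\sigma,T]\!]}.$$
The last term is predictable. So the integrand of the $\mathcal E$-martingale $Y$ equals $Z$ a.e. on $[\![\sigma]\!]$. This contradicts (6).

**Case 2: $\Delta C=0$ on $A$.**

Now $\langle N\rangle$ is continuous, so $N$ is quasi-left-continuous. Let $|N|\le b$ and take $c\ge4b$. Define
$$Y^n=\sum_j1_{(t_{j-1},t_j]}\cdot\mathcal E_\cdot[N_{t_j}].$$
By (6), $Y^n=Z^n\cdot M-g(Z^n)\cdot C$ with $Z^n\in\Lambda_c$ a.e. We show that $Z^n\to Z$ in $\mu$-measure.

Put $X=Y^n-N$. On $[t_{j-1},t_j]$, the process $\mathcal E_\cdot[N_{t_j}]-N$ has the same increments as $X$ and vanishes at $t_j$. Apply integration by parts to its square and sum over $j$. For every stopping time $\theta$ we obtain

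$$[X]_\theta\le r_n^2-2\int_{(0,\theta]}R^n_{t-}\,dX_t,\tag{8}$$

because only the interval containing $\theta$ can contribute a positive boundary term.

Fix $\gamma$ and $0<\delta\le1/(8\gamma)$. Take $\theta=\tau_\gamma\wedge\inf\{t<T:|R^n_t|>\delta\}$, so that $|R^n_-|\le\delta$ on $(0,\theta]$. Put
$$e=E\int_{(0,\theta]}|Z^n-Z|^2dC.$$

The bracket of a local martingale with a predictable finite variation process is a local martingale. So, up to a local martingale, $[X]$ is at least $|Z^n-Z|^2\cdot C$. Localize further, so that $e$ is finite and all local martingales involved are martingales. By (8), (7), (5) and $E\int_0^T|Z|^2dC\le b^2$,

$$e\le Er_n^2+2\delta\,E\int_{(0,\theta]}|g(Z^n)|\,dC\le Er_n^2+2\delta\,(1+c+2\gamma e+2\gamma b^2).$$

Since $4\delta\gamma\le1/2$, this gives
$$e\le2Er_n^2+4\delta(1+c+2\gamma b^2).$$
Monotone convergence removes the extra localization. For $\eta>0$,
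$$\mu\big(|Z^n-Z|>\eta,\ t\le\tau_\gamma\big)\le e/\eta^2+E[C_T1_{\{r_n>\delta\}}].$$

Let $n\to\infty$, using Lemma 10 and $r_n\le2b$. Then let $\delta\to0$, and finally $\gamma\to\infty$. We conclude that $Z^n\to Z$ in measure. Since $\Lambda_c$ is closed, $Z\in\Lambda_c$ a.e., a contradiction.

### 4.4 End of the proof

Since $g=h$, the generator is continuous quadratic. By Theorem 2 for $\mathcal E$ and $\mathcal E^*$, the bounded càdlàg $\mathcal E$-martingales are exactly the bounded solutions of (2). This gives existence and uniqueness.

For an $\mathcal E$-supermartingale decomposed as in (1), the bound (7) gives $\int_0^T|g(Z)|\,dC<\infty$ a.s. The process $V=(k-g(Z))\cdot C+K$ has the required properties. It is unique by (6). ∎

## 5. Proof of Corollary 5

Put $f=\sup_{z\in D}(g^Q(z)-g(z))$. Since $g^Q$ is continuous on each $D_c$ and $g^Q(0)=g(0)=0$,
$$f=\sup_{c,j}\big(g^Q(Z^{c,j})-k^{c,j}\big)^+\quad\text{a.e.}$$
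In particular, $f$ has a predictable version. By Theorem 3, for every integrand $Z\in D_c$ the process $N^Z=Z\cdot M-g^Q(Z)\cdot C$ is a local $Q$-martingale.

Let $\xi\in L^\infty(\mathcal F_t)$, and let $Y=\mathcal E_\cdot[\xi]$ have integrand $Z$. Since $Y$ is a supersolution,
$$Y_{t\wedge\tau}-Y_{s\wedge\tau}\le N^Z_{t\wedge\tau}-N^Z_{s\wedge\tau}+\int_{(s,t]}f\,dC.$$
Take conditional $Q$-expectations and let $\tau$ run through a localizing sequence. This proves "$\le$".

Conversely, let $f_m\uparrow f$ be the finite maxima in the formula for $f$. By pasting, $f_m=g^Q(Z)-k$ for some $c$ and some $(Z,k)\in\mathcal K_c$. Put $Y=Z\cdot M-k\cdot C=N^Z+f_m\cdot C$. Stop so that $Y^\tau$ and $(N^Z)^\tau$ are bounded. Then $\xi=Y_{t\wedge\tau}-Y_{s\wedge\tau}$ satisfies $\mathcal E_s[\xi]\le0$, so
$$\alpha_{s,t}(Q)\ge E_Q\Big[\int_{(s\wedge\tau,\,t\wedge\tau]}f_m\,dC\ \Big|\ \mathcal F_s\Big].$$
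Remove the localization and let $m\to\infty$. ∎

## 6. Proof of Theorem 4

The filtration is now Brownian, so every adapted càdlàg process is predictable. Minimal supersolutions were constructed in [13, 15] for generators bounded below by an affine function. We need the following limit theorem under (Q). It is in the spirit of Peng [20] and uses a truncation argument of the type introduced by Boccardo and Murat [3].

**Lemma 11.** *Let $g$ be a generator. Let $Y^n$ be uniformly bounded supersolutions converging pointwise to $\tilde Y$. Then there is a supersolution $Y$ with $Y_t\le\tilde Y_t$ a.s. for every $t$. Equality holds a.s. for $t=T$ and for all but countably many $t$.*

*Proof.* Fix $\gamma$, and put
$$\tau=\inf\Big\{t:\int_0^ta^\gamma ds>1\Big\}\wedge T,\qquad J_t=\int_0^{t\wedge\tau}a^\gamma ds,\qquad\phi(y)=-e^{-2\gamma y}.$$
For $u<0$ and $\zeta\in\mathbb R^d$, define
$$\psi(t,u,\zeta)=1_{\{t\le\tau\}}\,2\gamma|u|\,\big(g(t,z)+a^\gamma_t+\gamma|z|^2\big),\qquad z=\frac{\zeta}{2\gamma|u|}.$$
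This function is nonnegative, and lower semicontinuous in $(u,\zeta)$.

By Itô's formula, a bounded càdlàg process $Y$ stopped at $\tau$ is a supersolution if and only if $U=\phi(Y-J)$ is a supermartingale whose Doob–Meyer decomposition satisfies

$$U=U_0+\zeta\cdot W-V,\qquad dV\ge\psi(t,U,\zeta)\,dt.\tag{9}$$

Let $U^n,\zeta^n,V^n$ correspond to $(Y^n)^\tau$. The limit $\tilde U$ of the $U^n$ is a bounded supermartingale, bounded away from $0$. Let $U$ be its process of right limits along $\mathbb T$, with $U_T=\tilde U_T$. Then $U$ is a càdlàg supermartingale, constant after $\tau$. We have $U_t\le\tilde U_t$ a.s., with equality outside a countable set of times. Write $U=U_0+\zeta\cdot W-V$.

The expectations $E[V^n_T+V_T]$ are bounded in $n$. Take a convex $\chi\in C^2(\mathbb R)$ with $|\chi'|\le2\delta$ and $\chi''\ge1$ on $[-\delta,\delta]$. Itô's formula for $\chi(U^n-U)$ gives
$$E\int_0^T1_{\{|U^n-U|\le\delta\}}|\zeta^n-\zeta|^2dt\le\kappa\delta,$$
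with $\kappa$ independent of $n$ and $\delta$. Since $U^n\to U$ in $P\otimes dt$-measure, it follows that $\zeta^n\to\zeta$ in measure.

For non-exceptional times $s<t$ and $F\in\mathcal F_s$, Fatou's lemma along a subsequence now gives
$$E[1_F(U_s-U_t)]\ge E\Big[1_F\int_s^t\psi(r,U_r,\zeta_r)\,dr\Big].$$
By right continuity, $U+\int_0^\cdot\psi\,dr$ is a supermartingale. So (9) holds, and $\phi^{-1}(U)+J$ is a supersolution.

On $\{\tau=T\}$, this supersolution is the process $Y$ of right limits of $\tilde Y$ along $\mathbb T$, with $Y_T=\tilde Y_T$. Letting $\gamma\to\infty$, we see that $Y$ coincides with supersolutions on events of probability tending to $1$. It is therefore a semimartingale, by the Bichteler–Dellacherie theorem. On each such event the two processes have the same $Z=d[Y,W]/dt$, hence the same decomposition (1). So $Y$ is a supersolution. ∎

**Proof of (a).** If $\mathcal E$ satisfies (F) and (R), its generator satisfies (NA) by Theorem 2 and (R). The generator determines $\mathcal E$, so the map is injective.

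For surjectivity, let $g$ be a generator satisfying (NA). Constants are supersolutions, and supersolutions are stable under stopping. They are also stable under the following two operations.

- *Minima.* By Tanaka's formula, $Y\wedge Y'-Y_0\wedge Y'_0$ equals $1_A\cdot Y+1_{A^c}\cdot Y'$ minus an increasing process, where $A=\{Y_-\le Y'_-\}$.
- *Concatenation.* If $\eta\in L^\infty(\mathcal F_t)$, $F\in\mathcal F_t$ and $Y_t\ge\eta+1_FY'_t$, then $Y1_{[0,t)}+(\eta+1_FY')1_{[t,T]}$ is a supersolution.

If a supersolution has $Y_T\ge0$, then $Y\ge0$. To see this, apply (NA) to $1_{\{Y_t<0\}}(Y-Y_t)1_{[t,T]}$.

Fix $\xi\in L^\infty$. The class of supersolutions with $Y_T=\xi$ contains $\|\xi\|_\infty1_{[0,T)}+\xi1_{\{T\}}$. It is stable under minima and bounded below by $-\|\xi\|_\infty$. Choose a decreasing sequence in this class that minimizes $E\int_0^TY\,dt$. Lemma 11 gives a minimizer $Y$.

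If $Y'$ is any supersolution with $Y'_T\ge\xi$, then $Y\wedge Y'=Y$ a.e. By right continuity, $Y\le Y'$. We define $\mathcal E_t[\xi]=Y_t$ and check the axioms.

- Monotonicity and $\mathcal E_t[0]=0$ follow from the above, and (R) follows from (NA).
- Concatenating a large constant with $Y+\eta$ gives $\mathcal E_t[\xi+\eta]\le\mathcal E_t[\xi]+\eta$. Applying this to $\xi+\eta$ and $-\eta$ gives equality.
- Stopping $Y$ at $t$ gives $\mathcal E_s[Y_t]\le Y_s$ for $s\le t$. Concatenating $\mathcal E_\cdot[Y_t]$ with $Y$ at time $t$ gives the reverse inequality.
- If $\xi_n\uparrow\xi$, Lemma 11 gives $\mathcal E_t[\xi]\le\lim_n\mathcal E_t[\xi_n]$. This proves (F).

It remains to show that $g$ is the generator of $\mathcal E$. By stopping, every $g$-supersolution is an $\mathcal E$-supermartingale. Conversely, let $Y$ be a bounded càdlàg $\mathcal E$-supermartingale. On the grid $\mathbb T_n$, put $Y^n_t=\mathcal E_t[Y_{t_j}]$ for $t_{j-1}\le t<t_j$, and $Y^n_T=Y_T$.

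The $Y^n$ are supersolutions by concatenation. They increase in $n$ and are at most $Y$. By (F) and right continuity, $Y^n_t\to Y_t$ a.s. for each $t$. Lemma 11 then shows that $Y$ is a supersolution. This proves surjectivity.

Finally, suppose $g\ge-\lambda(|z|+|z|^2)$. Then (Q) holds with $a^\gamma=\lambda^2/(4(\gamma-\lambda))$ for $\gamma>\lambda$. For a supersolution $Y$, the process $-e^{-2\lambda Y}$ is a bounded supermartingale under the equivalent measure with Girsanov kernel $-\lambda1_{\{Z\ne0\}}Z/|Z|$. This gives (NA).

**Proof of (b).** One direction is Theorem 3. For the other, let $\xi_n\to\xi$ be bounded and monotone, and let $\tilde Y$ be the limit of the solutions $Y^n$. Apply Lemma 11 to $Y^n$ with generator $g$, and to $-Y^n$ with generator $-g(t,-z)$.

We obtain a supersolution $Y$ and a subsolution $Y'$ with $Y_t\le\tilde Y_t\le Y'_t$. They agree at $T$ and at all but countably many times, so they are indistinguishable. Hence $\tilde Y$ is a modification of the bounded solution with terminal value $\xi$. In particular, $\mathcal E_0[\xi_n]\to\mathcal E_0[\xi]$. ∎

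## 7. The hypotheses cannot simply be dropped

**Cash additivity.** In the Brownian filtration, let $\mathcal E_t[\xi]=(E[\xi^3\mid\mathcal F_t])^{1/3}$. This family is time-consistent and strictly monotone, satisfies dominated convergence and fixes $L^\infty(\mathcal F_t)$. Let $\tau$ be the exit time of $W$ from $(-1,1)$. Then $(W^\tau)^{1/3}$ is an $\mathcal E$-martingale. It is not a semimartingale, because $|W^\tau|^{1/3}$ is not [23, Ch. IV].

**Continuity.** In the same filtration, let $A_n=\{W_T-W_{T-T/n}>1\}$. For $t<T$, let $L_t[\xi]$ be the weak* limit of $E[\xi1_{A_n}\mid\mathcal F_t]/P(A_n)$ along a fixed free ultrafilter. Put $\mathcal E_T[\xi]=\xi$ and
$$\mathcal E_t[\xi]=\tfrac12\big(E[\xi\mid\mathcal F_t]+L_t[\xi]\big),\qquad t<T.$$
Since $A_n$ is eventually independent of $\mathcal F_t$, this is a linear, strictly monotone dynamic expectation. For $A=\bigcup_nA_n$, the process $\mathcal E_\cdot[-1_A]$ jumps up by $1/2$ at time $T$ on the non-null event $A^c$. So it is not a supersolution for any generator.

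**Relevance.** Let $\Omega=\{1,2,\dots,\infty\}$, with all points of positive mass, and let $0=s_0<s_1<\dots\uparrow T$. For $s_n\le t<s_{n+1}$, put $\mathcal F_t=\sigma(\omega\wedge(n+1))$ and $\mathcal E_t[\xi](\omega)=\xi(\omega\wedge(n+1))$. This dynamic expectation satisfies (F). If $\xi(\omega)=(-1)^\omega$ for finite $\omega$, then $\mathcal E_\cdot[\xi]$ has no left limit at $T$ on $\{\omega=\infty\}$.

## References

1. M. Beiglböck, W. Schachermayer, B. Veliyev, A direct proof of the Bichteler–Dellacherie theorem and connections to arbitrage, *Ann. Probab.* 39 (2011).
2. J. Bion-Nadal, Time consistent dynamic risk processes, cadlag modification, arXiv:math/0607212. See also *Stochastic Process. Appl.* 119 (2009).
3. L. Boccardo, F. Murat, Almost everywhere convergence of the gradients of solutions to elliptic and parabolic equations, *Nonlinear Anal.* 19 (1992).
4. C. Castaing, M. Valadier, *Convex Analysis and Measurable Multifunctions*, Springer, 1977.
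5. S. N. Cohen, Representing filtration consistent nonlinear expectations as $g$-expectations in general probability spaces, *Stochastic Process. Appl.* 122 (2012).
6. F. Coquet, Y. Hu, J. Mémin, S. Peng, Filtration-consistent nonlinear expectations and related $g$-expectations, *Probab. Theory Related Fields* 123 (2002).
7. M. H. A. Davis, P. Varaiya, The multiplicity of an increasing family of $\sigma$-fields, *Ann. Probab.* 2 (1974).
8. F. Delbaen, The structure of m-stable sets and in particular of the set of risk neutral measures, *Séminaire de Probabilités XXXIX* (2006).
9. F. Delbaen, Y. Hu, X. Bao, Backward SDEs with superquadratic growth, *Probab. Theory Related Fields* 150 (2011). This proves ill-posedness for convex superquadratic generators; compare the automatic quadratic growth in Theorem 3.
10. F. Delbaen, S. Peng, E. Rosazza Gianin, Representation of the penalty term of dynamic concave utilities, *Finance Stoch.* 14 (2010).
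11. F. Delbaen, W. Schachermayer, A general version of the fundamental theorem of asset pricing, *Math. Ann.* 300 (1994).
12. C. Dellacherie, P.-A. Meyer, *Probabilities and Potential B*, North-Holland, 1982.
13. S. Drapeau, G. Heyne, M. Kupper, Minimal supersolutions of convex BSDEs, *Ann. Probab.* 41 (2013).
14. M. Ferrari, R. J. A. Laeven, E. Rosazza Gianin, M. Zullino, Characterization of BSDE-induced dynamic risk measures via acceptance sets, arXiv:2611.35922.
15. G. Heyne, M. Kupper, C. Mainberger, Minimal supersolutions of BSDEs with lower semicontinuous generators, arXiv:1110.3254.
16. F. Hiai, H. Umegaki, Integrals, conditional expectations, and martingales of multivalued functions, *J. Multivariate Anal.* 7 (1977).
17. Y. Hu, J. Ma, S. Peng, S. Yao, Representation theorems for quadratic $\mathcal F$-consistent nonlinear expectations, *Stochastic Process. Appl.* 118 (2008).
18. J. Jacod, A. N. Shiryaev, *Limit Theorems for Stochastic Processes*, 2nd ed., Springer, 2003.
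19. C. Kardaras, E. Platen, On the semimartingale property of discounted asset-price processes, arXiv:0803.1890.
20. S. Peng, Monotonic limit theorem of BSDE and nonlinear decomposition theorem of Doob–Meyer's type, *Probab. Theory Related Fields* 113 (1999).
21. S. Peng, Dynamically consistent nonlinear evaluations and expectations, arXiv:math/0501415.
22. S. Peng, Backward stochastic differential equation, nonlinear expectation and their applications, *Proc. ICM 2010*, Vol. I.
23. P. Protter, *Stochastic Integration and Differential Equations*, 2nd ed., Springer, 2004.
24. M. Royer, Backward stochastic differential equations with jumps and related non-linear expectations, *Stochastic Process. Appl.* 116 (2006).
25. S. Tang, W. Wei, Representation of dynamic time-consistent convex risk measures with jumps, *Risk Decis. Anal.* 3 (2012).
26. S. Zheng, On $g$-expectations and filtration-consistent nonlinear expectations, *Stochastic Process. Appl.* 178 (2024), 104464.
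27. S. Zheng, Representation theorems for dynamic convex risk measures, arXiv:2510.20660.
28. S. Zheng, S. Li, Representation for filtration-consistent nonlinear expectations under a general domination condition, arXiv:1502.01620.
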